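\documentclass[oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{con}[thm]{Construction}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bbH}{\mathbb H}
\newcommand{\D}{\mathbb D}
\newcommand{\N}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\rb}{\mathrm b}
\newcommand{\rc}{\mathrm c}
\newcommand{\HH}{\mathrm H}
\newcommand{\Hb}{\mathrm H_{\mathrm b}}
\newcommand{\Hc}{\mathrm H_{\mathrm c}}
\newcommand{\bu}{\bullet}
\DeclareMathOperator{\GL}{GL}
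\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Sharp stability in bounded cohomology]{A sharp stability range for the bounded cohomology of classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the continuous bounded cohomology of the classical Lie groups in degree $q$ is stable from rank about $q/2$ on. The range is sharp for the real symplectic, unitary and real orthogonal families. The proof compares bounded with ordinary continuous cohomology by means of a complex of Levi subgroups. It also shows that the continuous bounded cohomology of the real, complex and quaternionic general linear groups is finite-dimensional in every degree.
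\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bounded-cohomological stability and its range}
Write $\Hb^\bu$ and $\Hc^\bu$ for continuous bounded cohomology and continuous cohomology with trivial real coefficients. A function $r(q)$ is a \emph{stability range} for a sequence of Lie groups $G_0<G_1<\cdots$ if the restriction $\Hb^q(G_{r+1})\to\Hb^q(G_r)$ is bijective for all $r\geq r(q)$. The isomorphism conjecture \cite{Mon06} asserts that $\Hb^\bu=\Hc^\bu$ for connected semisimple Lie groups with finite center. It would give the classical families a range of about $q/2$. The known ranges are much weaker.
\begin{itemize}[leftmargin=20pt]
\item Monod \cite{Mon04} obtained a linear range for general linear groups; see also \cite{DMH0}.
\item De la Cruz Mengual and Hartnick \cite{DMH} proved stability for symplectic, orthogonal and unitary groups, with a range exponential in $q$. They left the quaternionic isometry groups open.
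\item Kastenholz and Sroka \cite{KS} obtained the range $2q+3$ for $\Sp_{2r}(\R)$ and $\OO(r,r)$, by way of arithmetic lattices.
\item Better bounds exist in low degrees. De la Cruz Mengual \cite{DM} treated complex groups in degree three. Blatz \cite{Bla} proved injectivity in degree four for $r\geq2$ in the complex symplectic and odd orthogonal families (we follow the account in \cite{GCQ}).
\end{itemize}
This article establishes the range $q/2$ in all degrees, without assuming any case of the conjecture.

\subsection{Main results}
We attach an offset $\epsilon$ to each classical sequence $(G_r)_{r\geq0}$ as follows:
\begin{equation}\label{families}
\begin{array}{lll}
\epsilon=0: & \Sp_{2r}(\R),\quad \Sp_{2r}(\C),\quad \OO_{2r+1}(\C),&\\[2pt]
 & \OO(d+r,r),\quad \UU(d+r,r),\quad \Sp(d+r,r) & (d\in\N),\\[2pt]
 & \SO^*(4r+2d) & (d\in\{0,1\});\\[4pt]
\epsilon=1: & \OO_{2r}(\C),\quad \GL_r(\R),\quad\GL_r(\C),\quad\GL_r(\bbH).&
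\end{array}
\end{equation}

\begin{thmx}\label{A}
For every sequence in \eqref{families} and every $r\geq0$, the restriction
\[
\Hb^q(G_{r+1})\longrightarrow\Hb^q(G_r)
\]
is bijective for $q\leq 2r-\epsilon$ and injective for $q=2r+1-\epsilon$. In particular, $r(q)=\lceil (q+\epsilon)/2\rceil$ is a stability range.

The restriction is not injective for $q=2r+2$ if $G_r$ is $\Sp_{2r}(\R)$ or $\UU(d+r,r)$, or if $G_r=\OO(d+r,r)$ and $r$ is odd.
\end{thmx}

Thus, in even degree $q>0$, the real symplectic and the unitary groups stabilize at rank exactly $q/2$. As in \cite{DMH}, there are consequences for special groups and for lattices.

\begin{corx}\label{B}
The bijectivity and injectivity statements of Theorem~\ref{A} hold with $\epsilon=0$ for $\SU(d+r,r)$, for $\SO_{2r+1}(\C)$, and for $\SO(d+r,r)$ with $d$ odd. They hold with $\epsilon=1$ for $\SL_r(\C)$ and $\SL_r(\bbH)$.
\end{corx}

For instance, the vanishing of $\Hb^4(\SL_2(\C))$, due to Bucher and Savini \cite{BS}, implies that $\Hb^4(\SL_n(\C))=0$ for all $n$.

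\begin{corx}\label{Clat}
Let $G_r$ be $\Sp_{2r}(\R)$, $\Sp_{2r}(\C)$, $\SU(d+r,r)$ or $\Sp(d+r,r)$, and let $\Gamma_r<G_r$ be lattices with $\Gamma_r<\Gamma_{r+1}$. Then $\Hb^q(\Gamma_{r+1})\to\Hb^q(\Gamma_r)$ is bijective for $q\leq2r-1$ and injective for $q\leq 2r+1$.
\end{corx}

\subsection{Levi complexes associated with classical groups}
The Stiefel complexes of \cite{DMH} have dimension $r-1$, whereas Theorem~\ref{A} concerns degrees up to $2r$. We use a different complex.

\begin{con}\label{levi}
Let $G=G_r$ be one of the isometry groups in \eqref{families}, defined over $\D\in\{\R,\C,\bbH\}$. For $I=\{i_1<\dots<i_k\}\subset\{1,\dots,r\}$, the stabilizer of the standard isotropic flag with dimensions $I$ has the Levi subgroup
\[
L_I=\GL_{i_1}(\D)\times\GL_{i_2-i_1}(\D)\times\dots\times\GL_{i_k-i_{k-1}}(\D)\times G_{r-i_k},\qquad L_\emptyset=G.
\]
For $G=\GL_{r+1}(\D)$ we use the same formula with last factor $\GL_{r+1-i_k}(\D)$. Let $C_\rb$ and $C_\rc$ denote the complexes of bounded continuous and of continuous cochains. For $*\in\{\rb,\rc\}$, the \emph{Levi complex} $T_*(G)$ is the total complex of
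\[
C_*(G)\to\bigoplus_{|I|=1}C_*(L_I)\to\dots\to\bigoplus_{|I|=r}C_*(L_I).
\]
The arrows are alternating sums of restrictions, and $C^q_*(L_I)$ has degree $q+|I|$.
\end{con}

\begin{thmx}\label{Dlevi}
For $G$ as in Construction~\ref{levi}, we have $\HH^q(T_\rb(G))=0$ for $q<2r$, and the comparison map $\HH^{2r}(T_\rb(G))\to\HH^{2r}(T_\rc(G))$ is injective.
\end{thmx}

The proof uses the Tits building twice. This idea is due to Monod \cite{Mon10}, who used it to prove vanishing below twice the rank for coefficients without invariant vectors. We contract the building towards a random chamber, in the spirit of the random homotopies of \cite{DMH}.

\subsection{From Levi acyclicity to stability}
Block sum makes the chains of the general linear groups into an algebra, and the chains of the groups $G_r$ into a module over it. Given a K\"unneth formula, the Levi complexes are dual to the corresponding bar constructions. Bounded cohomology has no such formula in general. We obtain one from the following result.

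\begin{thmx}\label{E}
For $\D\in\{\R,\C,\bbH\}$ and all $n,q\in\N$, the space $\Hb^q(\GL_n(\D))$ is finite-dimensional.
\end{thmx}

Finite-dimensionality is a weak form of the isomorphism conjecture; in degrees below twice the rank it is posed as a question in \cite{CRH}. We pass to an ultrapower of $\D$, which carries a non-Archimedean valuation, and use the flatmate complex of its building. This complex was introduced by Bucher and Monod \cite{BM}, and Monod \cite{Mon24} proved that it is uniformly acyclic for discrete irreducible Euclidean buildings. We prove an equivariant version for a non-discrete building, keeping his use of nerves. Ultrapowers appear in bounded cohomology, for another purpose, in \cite{GLMR}.

Theorems~\ref{Dlevi} and~\ref{E} imply that the bounded chain algebra is obtained from the continuous one by adjoining generators whose degree is at least twice their rank. Such generators cannot destroy stability in the range $q/2$. The method of deducing stability from the position of generators is that of Galatius, Kupers and Randal-Williams; see \cite{GKRW}, where the tensor square of the Steinberg module plays a similar role.

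\begin{rem}
We do not claim sharpness for the remaining families in \eqref{families}, and we do not decide surjectivity in degree $2r+1-\epsilon$. The identity components $\SO_0(d+r,r)$, which are considered in \cite{DMH}, cannot be added to Corollary~\ref{B}. For even $r$ they have an unstable class in degree $r$; see Subsection~\ref{sharp}.
\end{rem}

\subsection{Notational conventions}
The set $\N$ contains $0$. The subscript $\rc$ means ``continuous'', and $*$ stands for either $\rb$ or $\rc$. The algebraic dual of a real vector space $V$ is $V^\vee$. The symmetric group $\mathfrak S_n$ is identified with the group of permutation matrices. Manifolds carry their Lebesgue measure class.

\section{Classical groups and their Levi complexes}

\subsection{Cochains}
Let $G$ be a Lie group with finitely many components. We write $C^q_*(G)=C_*(G^{q+1})^G$, and identify this space with $C_*(G^q)$ when convenient. The following facts are standard; see \cite[\S\S7--8]{Mon01} and \cite[Ch.~IX]{BW}.
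\begin{enumerate}[label=(F\arabic*),leftmargin=35pt]
\item For a closed subgroup $H<G$, the restriction $C_*(G^{\bu+1})^H\to C_*(H)$ and the inclusion $C_\rb(G^{\bu+1})^H\to L^\infty(G^{\bu+1})^H$ are quasi-isomorphisms.
\item Inner automorphisms act trivially on $\HH^\bu_*(G)$. A quotient map with amenable kernel induces an isomorphism in $\Hb^\bu$.
\item Let $H=L\ltimes U$ with $U$ unipotent. Then $\Hb^\bu(H)\to\Hb^\bu(L)$ is bijective. So is $\Hc^\bu(H)\to\Hc^\bu(L)$, provided that a central element of $L$ acts on the Lie algebra $\mathfrak u$ with all eigenvalues greater than $1$.
\end{enumerate}
The last assertion follows from the Hochschild--Serre spectral sequence, since the central element has no eigenvalue $1$ on $\HH^j(\mathfrak u)$ for $j>0$.

Let $\gamma_0,\gamma_1,\dots$ be independent random elements of $G$ with a common smooth, compactly supported density. Define
\begin{equation}\label{smooth}
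\begin{aligned}
\mathsf sf(g_0,\dots,g_q)&=\mathbb E\,f(g_0\gamma_0,\dots,g_q\gamma_q),\\
\mathsf pf(g_0,\dots,g_{q-1})&=\textstyle\sum_i(-1)^i\,\mathbb E\,f(g_0,\dots,g_i,g_i\gamma_i,\dots,g_{q-1}\gamma_{q-1}).
\end{aligned}
\end{equation}
These operators act on $L^\infty$ and on $C_\rb$, and commute with left translations. They satisfy $\mathsf s-1=d\mathsf p+\mathsf pd$, and $\mathsf s$ takes values in smooth functions.

\subsection{Stability of continuous cohomology}

\begin{lem}\label{cont}
For every sequence in \eqref{families} and $r\geq1$, the restriction $\Hc^\bu(G_r)\to\Hc^\bu(G_{r-1})$ is surjective, and its kernel lies in degrees $\geq2r-\epsilon$.
\end{lem}

\begin{proof}
By van Est's theorem, $\Hc^\bu(G)=(\bigwedge\mathfrak p^\vee)^K$, where $K$ is maximal compact and $\mathfrak g=\mathfrak k\oplus\mathfrak p$. We read off the claim from the classical description of these rings \cite{GHV,MT}.

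For the linear and the complex groups they are exterior algebras on trace forms, which are compatible with restriction. There is one generator in each of the following degrees $j$:
\[
\begin{array}{ll@{\qquad}ll}
\GL_r(\C): & j\text{ odd},\ j\leq2r-1; & \Sp_{2r}(\C): & j\equiv3\ (4),\ j\leq4r-1;\\
\GL_r(\R): & j\equiv1\ (4),\ j\leq2r-1; & \OO_{2r+1}(\C): & j\equiv3\ (4),\ j\leq4r-1;\\
\GL_r(\bbH): & j\equiv1\ (4),\ j\leq4r-3; & \OO_{2r}(\C): & j\equiv3\ (4),\ j\leq4r-5.
\end{array}
\]
The other rings are generated by Chern or Pontryagin forms, so restriction is again surjective. They have bases indexed by partitions $\lambda$:
\[
\begin{array}{lll}
\Sp_{2r}(\R): & \lambda\text{ has distinct parts}\leq r, & \text{degree }2|\lambda|;\\
\SO^*(4r+2d): & \lambda\text{ has distinct parts}\leq 2r+d-1, & \text{degree }2|\lambda|;\\
\UU(d+r,r): & \lambda\subset r\times(d+r), & \text{degree }2|\lambda|;\\
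\Sp(d+r,r): & \lambda\subset r\times(d+r), & \text{degree }4|\lambda|;\\
\OO(d+r,r): & \lambda\subset\lfloor r/2\rfloor\times\lfloor(d+r)/2\rfloor, & \text{degree }4|\lambda|.
\end{array}
\]
In each case, a generator or partition that occurs for $r$ but not for $r-1$ has degree at least $2r-\epsilon$.
\end{proof}

\subsection{Levi complexes of reductive groups}\label{red}
Let $G$ be the group of real points of a connected reductive $\R$-group. Let $\Delta$ be an ordered set of simple restricted roots, and put $r=|\Delta|$. For $I\subset\Delta$, let $L_I$ be the standard Levi subgroup with simple roots $\Delta\smallsetminus I$. Let $P_I$ and $P_I^-$ be the corresponding standard and opposite parabolic subgroups, and put $Y_I=G/P_I$ and $Y_I^-=G/P_I^-$. Define $T_*(G)$ as in Construction~\ref{levi}. By (F1) and (F3), restriction gives a quasi-isomorphism
\begin{equation}\label{flagmodel}
\Tot_{I}\,C_*(G^{\bu+1}\times Y_I)^G\longrightarrow T_*(G),
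\end{equation}
compatible with the comparison maps.

By the Bruhat decomposition, the orbit $O_{I,J}=G/(P_I\cap P_J^-)$ is open and conull in $Y_I\times Y_J^-$.

\begin{lem}\label{opp}
The restriction $C_*(G^{\bu+1}\times O_{I,J})^G\to C_*(L_{I\cup J})$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
We have $P_I\cap P^-_J=L_{I\cup J}\ltimes U$. The roots of $U$ are the positive roots whose support meets $I$ but not $J$, and the negative roots whose support meets $J$ but not $I$. Choose $X$ in the Lie algebra of the maximal split torus such that the simple roots take the value $1$ on $I\smallsetminus J$, the value $-1$ on $J\smallsetminus I$, and $0$ otherwise. Then $\exp X$ is central in $L_{I\cup J}$ and expands $\mathfrak u$. Apply (F1) and (F3).
\end{proof}

\section{Acyclicity of the Levi complex}

\subsection{Statement of the main result}
We keep the notation of Subsection~\ref{red} and prove the following form of Theorem~\ref{Dlevi}.

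\begin{thm}\label{redthm}
We have $\HH^q(T_\rb(G))=0$ for $q<2r$, and $\HH^{2r}(T_\rb(G))\to\HH^{2r}(T_\rc(G))$ is injective.
\end{thm}

This is trivial for $r=0$, so assume $r\geq1$.

\subsection{Contraction towards a random chamber}
The space $Y_I$ is the set of simplices of type $I$ in the Tits building, with $Y_\emptyset$ the empty simplex. For a manifold $X$, let $S(X)$ be the total complex of the spaces $L^\infty(X\times Y_I\times Y^-_J)$, placed in degree $|I|+|J|$, with the simplicial coboundaries of the two buildings.

\begin{lem}\label{ST}
The complex $S(X)$ is exact in degrees $<2r$. If an element of degree $2r$ is the coboundary of a family of measurable, possibly unbounded functions, then it is a coboundary in $S(X)$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the standard apartment, a sphere on which the simple roots are coordinates. Let $\tau_I\subset\Sigma$ be the simplex with stabilizer $P_I$, and put
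\[
\Sigma_I=\{x\in\Sigma\mid \alpha(x)\leq0\text{ for all }\alpha\in\Delta\smallsetminus I\}.
\]
This subcomplex contains $\tau_I$, increases with $I$, and is contractible for $I\neq\Delta$. It is fixed pointwise by $P_I\cap P_\Delta^-=L_I\cap P^-_\Delta$, since the negative roots of $L_I$ are non-negative on it. By induction on $|I|$, choose for each $I\neq\Delta$ a simplicial chain $c(\tau_I)$ in $\Sigma_I$ such that
\[
\partial c(\tau_I)=\tau_I-c(\partial\tau_I)
\]
in the augmented chain complex.

For $(y,z)=(gP_I,gP^-_\Delta)\in O_{I,\Delta}$, the chain $c(y,z)=g\,c(\tau_I)$ is well defined and satisfies $\partial c(y,z)=y-c(\partial y,z)$. For a chamber $y$ opposite to $z$, it follows that $a(y,z)=y-c(\partial y,z)$ is a cycle. Each simplex in these chains is given by a $G$-map between homogeneous spaces, so preimages of null sets are null.

Fix a probability measure $\nu$ in the Lebesgue class of $Y_\Delta^-$. The formulas
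\[
hf(y)=\int f(c(y,z))\,d\nu(z),\qquad \Pi f(y)=\int f(a(y,z))\,d\nu(z)
\]
define bounded operators on $L^\infty$, also in the presence of further variables. If we put $\Pi=0$ in degrees $<r$, then $1-\Pi=dh+hd$.

Construct $\Pi^-$ in the same way for the spaces $Y^-_J$. The identity of $S(X)$ is then homotopic to $\Pi\Pi^-$, which vanishes in degrees $<2r$. In degree $2r$, the function $\Pi\Pi^-f$ is an average of values of $f$ on products of two cycles. If $f$ is the coboundary of measurable functions, these values vanish almost everywhere. Then $\Pi\Pi^-f=0$, so $f$ is a coboundary in $S(X)$.
\end{proof}

\subsection{Proof of Theorems~\ref{redthm} and~\ref{Dlevi}}

\begin{proof}[Proof of Theorem~\ref{redthm}]
Put $\mathbb T_*=\Tot_{I,J}C_*(G^{\bu+1}\times O_{I,J})^G$. Fix $J\neq\emptyset$ and $\alpha\in J$. For $\alpha\notin I$, the map from the term $(I,J)$ to the term $(I\cup\{\alpha\},J)$ is a quasi-isomorphism by Lemma~\ref{opp}. Hence the part of $\mathbb T_*$ with second index $J$ is acyclic. Projecting to $J=\emptyset$ and using \eqref{flagmodel}, we obtain compatible quasi-isomorphisms $\mathbb T_*\to T_*(G)$. By (F1), $\mathbb T_\rb$ also includes quasi-isomorphically into
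\[
\mathbb T_\infty=\Tot_{I,J}L^\infty(G^{\bu+1}\times Y_I\times Y^-_J)^G.
\]

The part of $\mathbb T_\infty$ with $p+1$ group variables is $S(G^p)$, shifted by $p$. By Lemma~\ref{ST}, it is exact in total degrees $<2r+p$. Therefore $\mathbb T_\infty$ is exact in degrees $<2r$, and its projection to the part $p=0$ is injective on $\HH^{2r}$.

Suppose that a cocycle of degree $2r$ in $\mathbb T_\rb$ is a coboundary in $\mathbb T_\rc$. Then its component with $p=0$ is the coboundary of continuous functions on the orbits $O_{I,J}$. By Lemma~\ref{ST}, this component is a coboundary in $S(G^0)$. So the cocycle is trivial in $\HH^{2r}(\mathbb T_\infty)=\HH^{2r}(\mathbb T_\rb)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Dlevi}]
Unless $G$ is an orthogonal group, this is a case of Theorem~\ref{redthm}, after restriction of scalars for complex groups. Let $G$ be orthogonal, with $r\geq1$. Let $G'$ be its subgroup of determinant one, and let $Y_I$ be the space of isotropic flags with dimensions $I$. The quasi-isomorphism \eqref{flagmodel} still holds. By averaging over $G/G'$ and by (F1), the cohomology of $T_*(G)$ is a direct summand of that of
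\[
T'_*=\Tot_I C_*((G')^{\bu+1}\times Y_I)^{G'},
\]
compatibly with the comparison maps. If the form has dimension greater than $2r$, then the $Y_I$ are the flag manifolds of $G'$, and Theorem~\ref{redthm} applies.

Suppose that the form has dimension $2r$. For $r=1$, both $G$ and $L_{\{1\}}$ are amenable, so $T_\rb(G)$ is acyclic. For $r\geq2$, the group $G'$ has type $D_r$. Its last two simple roots, labelled $\pm$, correspond to the two families of Lagrangians. For $I\subset\{1,\dots,r-2\}$ we have
\[
Y_{I\cup\{r\}}=Y_{I\cup\{+\}}\sqcup Y_{I\cup\{-\}},\qquad Y_{I\cup\{r-1\}}=Y_{I\cup\{+,-\}},
\]
and $Y_{I\cup\{r-1,r\}}$ consists of two copies of $Y_{I\cup\{r-1\}}$. The cochains on the spaces $Y_{I\cup\{r-1\}}$ and their pullbacks to these double covers form an acyclic subcomplex of $T'_*$. The quotient is the left-hand side of \eqref{flagmodel} for $G'$, so Theorem~\ref{redthm} applies again.
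\end{proof}

\section{Finite-dimensionality for general linear groups}

This section proves Theorem~\ref{E}. Throughout, $G=\GL_n(\D)$ with $n\geq1$. We first show that enlarging $G$ to an ultrapower creates no new cohomology. We then deduce that, up to a small error, every simplex can be pushed into a compact set.

\subsection{Flat tuples over an ultrapower}
Fix a non-principal ultrafilter $\omega$ on $\N$. Put $F=\D^\N/\omega$, $\hat\R=\R^\N/\omega$ and $\hat G=\GL_n(F)$. Let $\cO\subset F$ be the ring of finite elements and $\fm$ its ideal of infinitesimals, so that $\cO=\D\oplus\fm$. Let $\Lambda$ be the quotient of the additive group $\hat\R$ by its finite elements. This is an ordered $\mathbb Q$-vector space, and $v(a)=-\log|a|\in\Lambda$ is a valuation with ring $\cO$. Choose a homomorphism $\lambda\mapsto t^\lambda$ from $\Lambda$ to $\hat\R_{>0}$ with $v(t^\lambda)=\lambda$. For $\lambda\in\Lambda^n$, the symbol $t^\lambda$ denotes the corresponding diagonal matrix.

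An \emph{$\cO$-lattice} is a right submodule $g\cO^n\subset F^n$ with $g\in\hat G$. The \emph{apartment} of a basis $u$ of $F^n$ consists of the $\cO$-lattices
\[
x_u(\lambda)=\textstyle\bigoplus_i u_it^{\lambda_i}\cO\qquad(\lambda\in\Lambda^n).
\]
We omit $u$ for the standard basis. A tuple $\Omega=(x_0,\dots,x_p)$ is \emph{flat} if it lies in an apartment.

Every flat tuple is $\hat G$-equivalent to a \emph{normal form} $(x(\lambda^0),\dots,x(\lambda^p))$ with $\lambda^0=0$. The normal form is unique up to $\mathfrak S_n$. Indeed, for $\mu\in\Lambda^p$, the image of $x_0\cap\bigcap_{k\geq1}x_kt^{-\mu_k}$ in $x_0/x_0\fm$ has dimension
\[
\#\{i\mid\lambda_i^k\leq\mu_k\text{ for all }k\geq1\},
\]
and these numbers determine the multiset of the vectors $(\lambda_i^1,\dots,\lambda_i^p)$.

Let $\mathfrak o_\Omega$ be the ring of matrices that map each $x_k$ into itself. Its unit group is the stabilizer $\hat G_\Omega$. The \emph{hull} $[\Omega]$ is the set of all $\cO$-lattices that $\mathfrak o_\Omega$ maps into themselves. It increases with $\Omega$ and is fixed pointwise by $\hat G_\Omega$. If $x_k=x_u(\lambda^k)$, then in the basis $u$ we have
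\begin{equation}\label{order}
\mathfrak o_\Omega=\{(a_{ij})\mid v(a_{ij})\geq m_{ij}\},\qquad m_{ij}=\max_k(\lambda^k_i-\lambda^k_j).
\end{equation}
This ring contains the diagonal idempotents. Hence
\[
[\Omega]=\{x_u(\mu)\mid\mu_i-\mu_j\leq m_{ij}\text{ for all }i,j\}.
\]

\begin{prop}\label{flat}
The augmented chain complex of flat tuples has a $\GL_n(\cO)$-equivariant contracting homotopy that is $\ell^1$-bounded in each degree.
\end{prop}

\begin{proof}
\emph{Step 1: cutting an apartment into pieces.}
For independent $y_1,\dots,y_k\in F^n$, let $y_1^*,\dots,y_k^*$ be the unnormalized Gram--Schmidt vectors for the standard Hermitian form. Put $\nu(y_1,\dots,y_k)=\sum_jv(|y_j^*|)$. This is a fixed multiple of the valuation of a Euclidean volume, so it is symmetric in its arguments.

Call an $\cO$-basis $y$ of $x$ \emph{reduced} if $\nu(y_1,\dots,y_k)\leq\nu(y_1,\dots,y_{k-1},y_j)$ whenever $j\geq k$. Every basis has a reduced reordering. If $y$ is reduced, its Gram--Schmidt coefficients lie in $\cO$, and $v(|y_1^*|)\leq\dots\leq v(|y_n^*|)$. Thus $y^*$ is an orthogonal $\cO$-basis of $x$. By the Cauchy--Binet formula over $\hat\R$, any $k$ independent vectors of $x$ then have $\nu$-value at least $\nu(y_1,\dots,y_k)$. Consequently the reduced bases of $x$ are exactly the bases that minimize
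\[
\ell(y)=\textstyle\sum_{k=1}^n\nu(y_1,\dots,y_k).
\]
Denote the minimum by $\phi(x)$.

Fix a basis $u$ of $F^n$. For $w\in\mathfrak S_n$, the basis $(u_{w(k)}t^{\lambda_{w(k)}})_k$ of $x_u(\lambda)$ has $\ell$-value
\[
\ell_w(\lambda)=c_w+\textstyle\sum_k(n+1-k)\lambda_{w(k)}
\]
for a constant $c_w\in\Lambda$. So $\phi=\min_w\ell_w$ on the apartment of $u$, which is covered by the convex pieces $A_w=\{\ell_w=\phi\}$. The piece $A_w$ lies in the apartment of the Gram--Schmidt basis of $(u_{w(k)})_k$. That apartment contains $x(0)=\cO^n$, since unitary matrices lie in $\GL_n(\cO)$.

\emph{Step 2: straight tuples.}
Call a flat tuple \emph{straight} if it lies in one piece $A_w$. Equivalently, the value of $\phi$ at its barycenter is the mean of the values at its entries. This condition does not depend on the apartment. Indeed, by uniqueness of normal forms, two apartments containing $\Omega$ are related by an element of $\hat G_\Omega$. This element maps barycenter to barycenter, and it fixes the barycenter, which lies in $[\Omega]$. By Step 1, a straight tuple remains flat when $x(0)$ is added to it.

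\emph{Step 3: carriers.}
Let $K(\Omega)$ be the complex of straight tuples in $[\Omega]$. It is the union of the full simplices on the $n!$ sets $[\Omega]\cap A_w$, so it has the homology of their nerve. By Fourier--Motzkin elimination, the nerve is determined by the signs of finitely many rational linear forms in the $c_w$ and $m_{ij}$, in the same way over any ordered $\mathbb Q$-vector space. By the same elimination, any such pattern of signs realized in $\Lambda$ is realized in $\R$. The nerve is therefore that of a finite cover of a non-empty convex polyhedron in $\R^n$ by closed convex polyhedra. Hence $K(\Omega)$ is acyclic.

Moreover, every reduced $p$-cycle $z$ in $K(\Omega)$ bounds a chain of norm at most $C_p\|z\|_1$, with $C_p$ independent of $\Omega$. To see this, call two vertices equivalent if they lie in the same pieces, and send each vertex to a chosen representative of its class. The prism homotopy from the identity to this retraction stays in $K(\Omega)$ and has norm at most $p+1$. The retract is acyclic and has at most $2^{n!}$ vertices, so there are only finitely many possibilities for it.

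\emph{Step 4: the homotopy.}
By induction on the degree, Step 3 yields a bounded, augmentation-preserving chain map $\beta$ with $\beta(\Omega)$ supported in $K(\Omega)$. The full simplices on the hulls are cones. So we also obtain a bounded $h'$ with $1-\beta=\partial h'+h'\partial$ and with $h'(\Omega)$ supported in $[\Omega]$. Both maps can be chosen on orbit representatives and extended equivariantly, because $\hat G_\Omega$ fixes $[\Omega]$ pointwise. The required homotopy sends $\Omega$ to the sum of $h'(\Omega)$ and the cone over $\beta(\Omega)$ with apex $x(0)$.
\end{proof}

\subsection{Cochains on the space of frames}
Let $Z$ be the quotient of $\hat G$ by the kernel of the reduction $\GL_n(\cO)\to G$. A point of $Z$ is an $\cO$-lattice $x$ together with a basis of $x/x\fm$. The fiber $Z_x$ over $x$ is a right $G$-torsor, and we identify $Z_{x(0)}$ with $G$. Define $L^\infty(Z^{q+1})$ as the $\ell^\infty$-product of the spaces $L^\infty(Z_{y_0}\times\dots\times Z_{y_q})$, and similarly for unions of fibers.

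\begin{prop}\label{rigid}
The restriction $L^\infty(Z^{\bu+1})^{\hat G}\to L^\infty(G^{\bu+1})^G$ is a quasi-isomorphism.
\end{prop}

For a partition $\pi$ of the set $\{1,\dots,n\}$, let $L_\pi<G$ be the block diagonal subgroup. Let $\Lambda_\pi<\Lambda^n$ consist of the vectors that are constant on blocks. The union $Z_\pi$ of the fibers over the $x(\lambda)$ with $\lambda\in\Lambda_\pi$ is $\{t^\lambda g\}\cong\Lambda_\pi\times G$, and $\Lambda_\pi\times L_\pi$ acts on it factorwise. Put
\[
E_\pi=L^\infty(Z_\pi^{\bu+1})^{L_\pi},\qquad E^0_\pi=L^\infty(G^{\bu+1})^{L_\pi}.
\]
The \emph{partition of a tuple} $(x(\lambda^k))_k$ puts $i$ and $j$ in the same block if $\lambda^k_i-\lambda_j^k$ is independent of $k$. If $\Omega$ is in normal form and has partition $\pi$, then $L_\pi<\hat G_\Omega$.

\begin{lem}\label{stab}
For such $\Omega$, the restrictions $L^\infty(Z^{\bu+1})^{\hat G_\Omega}\to E_\pi\to E_\pi^0$ are quasi-isomorphisms. They remain so after taking $\ell^\infty$-products over any family of tuples in normal form.
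\end{lem}

\begin{proof}
We start with an observation. If a matrix $a$ maps an $\cO$-lattice $y$ into itself, then its characteristic polynomial over $\hat\R$ reduces to the real characteristic polynomial of the induced map on $y/y\fm$. So invertibility and unipotence of the induced map do not depend on $y$. Moreover, invertibility implies $ay=y$.

Now take finitely many $\cO$-lattices, and let their common stabilizer act on the spaces $y/y\fm$ for a non-empty subfamily. By the observation, the image is the set of invertible elements of a real subalgebra of $\prod\operatorname{End}(y/y\fm)$. Hence it is a closed subgroup. Also, an element that acts trivially on one of these spaces acts unipotently on all of them.

Let $(H,Z')$ be $(\hat G_\Omega,Z)$ or $(L_\pi,Z_\pi)$. Consider the double complex
\[
L^\infty\big((Z')^{q+1}\times G^{p+1}\big)^H\qquad(p,q\geq0),
\]
with augmentations given by the terms $q=-1$ and $p=-1$. We claim that it is exact in both directions, and that primitives can be chosen without increasing the norm. In the $q$-direction, a contraction is given by inserting $g_0\gamma\in G\subset Z'$ and averaging, where $g_0$ is the first $G$-variable and $\gamma$ is random as in \eqref{smooth}.

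In the $p$-direction, we may treat one $H$-orbit of products of fibers $Z_{\mathbf y}=Z_{y_0}\times\dots\times Z_{y_q}$ at a time. The stabilizer of $\mathbf y$ in $H$ acts on $Z_{\mathbf y}\times G$ through a closed subgroup $\bar H<G^{q+1}\times G$. Its projection to $G^{q+1}$ has closed image, and the kernel $U$ consists of unipotent elements. For $H=\hat G_\Omega$ this was shown above, and for $H=L_\pi$ it is clear, with $U$ trivial. If $X$ is the orbit space of $Z_{\mathbf y}$, a Borel section gives
\[
L^\infty(Z_{\mathbf y}\times G^{p+1})^{\bar H}\cong L^\infty(X\times G^{p+1})^U.
\]
By integration, a cocycle on the right has a primitive of no larger norm. Such primitives form a weak-$*$ compact convex set. The group $U$ is nilpotent by Kolchin's theorem, so it fixes one of them. This proves the claim.

Both augmentations are therefore quasi-isomorphisms, and the same holds with $G$ in place of $Z'$. Comparing the two double complexes by restriction shows that
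\[
L^\infty((Z')^{\bu+1})^H\to L^\infty(G^{\bu+1})^H
\]
is a quasi-isomorphism. By the norm bounds, the same argument applies to $\ell^\infty$-products.

Finally, by \eqref{order}, $\hat G_\Omega$ acts on $G$ through the group of invertible matrices supported on $\{(i,j)\mid m_{ij}=0\}$. This is the semidirect product of $L_\pi$ with a unipotent group. By (F1) and (F3), the map $L^\infty(G^{\bu+1})^{\hat G_\Omega}\to E^0_\pi$ is a quasi-isomorphism. Only finitely many such maps occur. The open mapping theorem, applied to their cones, gives the statement about products.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigid}]
Let $\mathcal D^{p,q}$ be the space of bounded $\hat G$-equivariant maps from flat $(p+1)$-tuples to $L^\infty(Z^{q+1})$. Translating the homotopy of Proposition~\ref{flat} gives contractions $h_x$, indexed by the $\cO$-lattices, with $h_{gx}=gh_xg^{-1}$. Using $h_{y_0}$ on $Z_{y_0}\times\dots\times Z_{y_q}$ contracts the augmented complex in the $p$-direction. So $L^\infty(Z^{\bu+1})^{\hat G}\to\Tot\mathcal D$ is a quasi-isomorphism.

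Passing to a face does not increase the number of blocks of a tuple. Hence the cochains that vanish on tuples with fewer than $m$ blocks form a subcomplex $\mathcal D_m$, with $\mathcal D_1=\mathcal D$ and $\mathcal D_{n+1}=0$. For a Banach $\Lambda_\pi$-module $E$, or a complex of these, let $K_\pi(E)$ be the total complex of bounded equivariant maps $\Lambda_\pi^{\bu+1}\to E$ that vanish on tuples whose partition is strictly coarser than $\pi$. Restriction defines a chain map
\begin{equation}\label{gr}
\Tot(\mathcal D_m/\mathcal D_{m+1})\longrightarrow\Big(\bigoplus_{\pi\text{ with }m\text{ blocks}}K_\pi(E_\pi)\Big)^{\mathfrak S_n}.
\end{equation}
Normal forms are unique up to $\mathfrak S_n$, and the stabilizer in $\mathfrak S_n$ of a normal form lies in $L_\pi$. So for fixed $p$, the map \eqref{gr} is an $\ell^\infty$-product of the first maps in Lemma~\ref{stab}. It is therefore a quasi-isomorphism.

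The pullback $E^0_\pi\to E_\pi$ along $\Lambda_\pi\times G\to G$ is a section of the second map in Lemma~\ref{stab}. It is equivariant for the trivial $\Lambda_\pi$-action on $E_\pi^0$. Thus $K_\pi(E_\pi^0)\to K_\pi(E_\pi)$ is a quasi-isomorphism.

Let $E$ be a dual Banach space with trivial action, and let $\pi_0$ be the partition with one block. Since $\Lambda_\pi$ is abelian, its bounded cochain complex with coefficients in $E$ has cohomology $E$, in degree zero. In particular, its restriction to $K_{\pi_0}(E)$ is a quasi-isomorphism. The kernel of this restriction is filtered by the number of blocks. The graded pieces are the $K_{\pi'}(E)$, where $\pi'\neq\pi_0$ is coarser than or equal to $\pi$. By induction on the number of blocks, $K_\pi(E)$ is acyclic for all $\pi\neq\pi_0$.

We apply this to the terms of $E^0_\pi$ and conclude that $\Tot\mathcal D_2$ is acyclic. We also see that evaluation at $x(0)$, followed by restriction to $G$, is a quasi-isomorphism from $\Tot(\mathcal D/\mathcal D_2)$ to $E^0_{\pi_0}=L^\infty(G^{\bu+1})^G$. The proposition follows.
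\end{proof}

\subsection{Pushing simplices into a compact set}
Equip $G$ with the proper left-invariant metric
\[
\varrho(g,h)=\log(1+\|g^{-1}h-1\|)+\log(1+\|h^{-1}g-1\|),
\]
and $Q_q=G\backslash G^{q+1}$ with the quotient of the maximum metric. We call the points of $Q_q$ \emph{simplices}. The face maps are $1$-Lipschitz. Let $\Lip(Q_q)$ be the space of bounded Lipschitz functions, normed by the larger of the supremum norm and the Lipschitz constant. In \eqref{smooth}, $\mathsf p$ preserves Lipschitz functions, and $\mathsf s$ is a bounded operator from $L^\infty$ to $\Lip$.

A \emph{chain} is a finite real combination of simplices. It has \emph{size at most $C$} if it has at most $C$ terms, with coefficients of modulus at most $C$. Let $\|z\|$ be the norm of a chain $z$ as a functional on $\Lip$. Lipschitz functions extend from subsets without increase of norm. So $\|z\|$ is a continuous function of the coefficients of $z$ and of the mutual distances of its simplices, truncated at $2$.

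The same definitions apply to $\hat Q_q=Q_q^\N/\omega$, with the $[0,\infty]$-valued limit pseudometric. A sequence of chains of bounded size has an ultralimit on $\hat Q_q$, whose norm is the $\omega$-limit of the norms. The space $\Lip(\hat Q_q)$ consists of the bounded $\hat G$-invariant functions on $Z^{q+1}$ that are uniformly Lipschitz on products of fibers. Call a simplex of $\hat Q_q$ \emph{finite} if it is represented by a bounded sequence. Equivalently, its vertices lie in one fiber of $Z$.

The restriction in Proposition~\ref{rigid} is surjective, and its kernel consists of the cochains that vanish on finite simplices. This kernel is therefore acyclic. The operators \eqref{smooth} act on it, since $G$ acts on $Z$ from the right. If $f=dg$ in this kernel and $f$ is Lipschitz, then $\mathsf sg-\mathsf pf$ is a Lipschitz primitive. By the open mapping theorem, there are constants $K_q>0$ with the following property.
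\begin{enumerate}[label=(P),leftmargin=30pt]
\item Every cocycle $f\in\Lip(\hat Q_q)$ that vanishes on finite simplices has a primitive that vanishes on finite simplices and has norm at most $K_q\|f\|$.
\end{enumerate}

\begin{lem}\label{push}
For $q\geq0$ and $\eta>0$, there exist $C$ and Borel maps $h_{q-1}$, $h_q$, $\kappa$ with countable images, defined on $Q_{q-1}$, $Q_q$, $Q_q$, with the following properties. Their values are chains of size at most $C$, of degree $q$, $q+1$, $q$ respectively. All simplices of $\kappa(\xi)$ have diameter at most $C$. Finally,
\[
\|\xi-h_{q-1}(\partial\xi)-\partial h_q(\xi)-\kappa(\xi)\|<\eta\qquad\text{for all }\xi\in Q_q.
\]
\end{lem}

\begin{proof}
Since $Q_0$ is a point, for $q=0$ we take $h_{-1}=h_0=0$ and $\kappa=\mathrm{id}$. Let $q\geq1$. Take $h_{q-2},h_{q-1},\kappa'$ from the induction hypothesis, with error $\eta'=\eta/(2(q+1)K_q)$. The chains $z(\xi)=\xi-h_{q-1}(\partial\xi)$ have bounded size, and
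\begin{equation}\label{almost}
\|\partial z(\xi)-\kappa'(\partial\xi)\|\leq(q+1)\eta'.
\end{equation}
We claim that there is $C$ such that every $\xi$ admits chains $b,k$ of size at most $C$, with all simplices of $k$ of diameter at most $C$, and with $\|z(\xi)-\partial b-k\|<\eta$.

Otherwise, let $\xi_m$ be a counterexample for $C=m$, and let $z$ be the ultralimit of the $z(\xi_m)$. Let $f\in\Lip(\hat Q_q)$ be a cocycle of norm at most $1$ that vanishes on finite simplices, and let $g$ be a primitive as in (P). The ultralimit of the $\kappa'(\partial\xi_m)$ consists of finite simplices, so \eqref{almost} gives
\[
|f(z)|=|g(\partial z)|\leq K_q(q+1)\eta'=\eta/2.
\]
Every bounded functional on chains is given by an element of $\Lip(\hat Q_q)$ of the same norm. By the Hahn--Banach theorem, there are therefore chains $b,k$ on $\hat Q_{q+1},\hat Q_q$ such that $k$ consists of finite simplices and $\|z-\partial b-k\|<\eta$. Representing $b$ and $k$ by sequences contradicts the choice of $\xi_m$ for $\omega$-almost all $m$. This proves the claim.

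The inequality in the claim is strict. So, after increasing $C$, we may take $(b,k)$ from a fixed countable list, using rational coefficients and countable dense sets of simplices. Let $(h_q(\xi),\kappa(\xi))$ be the first pair in the list that works for $\xi$. This is a Borel function of $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}]
Let $\mathcal Z\subset\Lip(Q_q)$ be the Banach space of Lipschitz cocycles. By \eqref{smooth}, it surjects onto $\Hb^q(G)$. Let $c$ be the norm of $\mathsf s\colon L^\infty\to\Lip$ in degree $q$, and apply Lemma~\ref{push} with $\eta=1/(2c)$. Define
\[
A\colon\mathcal Z\to\mathcal Z,\qquad Af=\mathsf s\big(f-d(f\circ h_{q-1})\big).
\]
Then $f-Af$ is the coboundary of a bounded continuous cochain.

Since $f$ is a cocycle, Lemma~\ref{push} gives $\|Af-\mathsf s(f\circ\kappa)\|\leq\frac12\|f\|$. The operator $f\mapsto\mathsf s(f\circ\kappa)$ from $\mathcal Z$ to $\Lip(Q_q)$ factors through the continuous functions on the compact set of simplices of diameter at most $C$. By the Arzel\`a--Ascoli theorem, it is compact. Hence, for every $\theta\in[0,1]$, the operator $1-\theta A$ on $\mathcal Z$ has closed range and finite-dimensional kernel. The index of semi-Fredholm operators is locally constant, so $1-A$ has index zero. Its range thus has finite codimension in $\mathcal Z$, and it consists of coboundaries.
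\end{proof}

\section{The stability argument}

\subsection{A comparison principle}
In this subsection, real chain complexes carry a homological degree $q\geq0$ and an additional grading by a \emph{weight} $n\geq0$. The \emph{excess} of a bidegree is $q-2n$. We write $X\geq e$ if the homology of $X$ vanishes in excess less than $e$.

An \emph{algebra} is a graded-commutative differential graded algebra whose part of weight zero is $\R$. If $\sigma$ is an element of weight $1$ and degree $0$ and $X$ is a module, then $X/\sigma$ denotes the mapping cone of multiplication by $\sigma$. For an algebra $R$ with augmentation ideal $\bar R$, the groups $\Tor^R(\R,X)$ are the homology of the bar construction $\bigoplus_k\bar R[1]^{\otimes k}\otimes X$. In particular,
\begin{equation}\label{barest}
\bar R\geq-1\ \text{ and }\ X\geq e\quad\Longrightarrow\quad\Tor^R(\R,X)\geq e.
\end{equation}

\begin{prop}\label{alg}
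Let $R'\to R$ be a morphism of algebras, and let $M'\to M$ be a compatible morphism of modules. Let $\sigma\in R'$ have weight $1$, degree $0$ and non-zero class in $\HH(R)$. Let $\epsilon\in\{0,1\}$, and assume:
\begin{enumerate}[label=\emph{(\roman*)},leftmargin=30pt]
\item $R'/\sigma\geq-1$ and $M'/\sigma\geq-\epsilon$;
\item $\Tor^{R'}(\R,\R)\to\Tor^R(\R,\R)$ is surjective in excess $\leq-1$;
\item $\Tor^{R'}(\R,M')\to\Tor^R(\R,M)$ is surjective in excess $\leq0$.
\end{enumerate}
Then $R/\sigma\geq-1$ and $M/\sigma\geq-\epsilon$.
\end{prop}

\begin{proof}
Let $\Sym$ denote the free graded-commutative algebra. Adjoining generators weight by weight, as in the construction of minimal models \cite{FHT}, gives compatible quasi-isomorphisms
\[
S'=\Sym(V)\to R',\qquad S=S'\otimes\Sym(W)\to R.
\]
Here $\sigma\in V$, and $dV$ is decomposable. The differential of a generator in $W$ involves only $S'$ and generators in $W$ of smaller weight. We may replace $R'$ and $R$ by $S'$ and $S$.

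Let $Q$ be the homology of the complex $V\oplus W$ of indecomposables of $S$. There is an exact sequence
\[
V_q\to Q_q\to W_q\to V_{q-1}\to Q_{q-1}.
\]
The Koszul computation of $\Tor$ for free algebras identifies the map in (ii) with $\Sym(V[1])\to\Sym(Q[1])$. Explicitly, one sends $[a_1|\cdots|a_k]$ to $1/k!$ times the product of the suspended indecomposable parts of the $a_i$.

\emph{The space $W$ lies in excess $\geq0$.} Let $x\in Q$ be homogeneous and not in the image of $V$. Since $\sigma\neq0$ in $Q$, the product $\sigma[1]\cdot x[1]$ is not in the image of $\Sym(V[1])$. It has the same excess as $x$. By (ii), $x$ has excess $\geq0$.

Next, the quotient algebra $\bar S=\Sym(V/\R\sigma)$ is quasi-isomorphic to $R'/\sigma$. By (i) and \eqref{barest}, the space $\Tor^{\bar S}(\R,\R)=\Sym((V/\R\sigma)[1])$ lies in excess $\geq0$. So $V/\R\sigma$ lies in excess $\geq-1$, and hence so does the kernel of $V\to Q$. The exact sequence now proves the assertion about $W$.

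For an $S'$-module $X$, filter $(S\otimes_{S'}X)/\sigma$ by the weight in $\Sym(W)$. The associated graded complex is $\Sym(W)\otimes X/\sigma$. Hence $X/\sigma\geq e$ implies $(S\otimes_{S'}X)/\sigma\geq e$. Taking $X=S'$ gives $S/\sigma\geq-1$. Taking $X=M'$ gives $M_1/\sigma\geq-\epsilon$, where $M_1=S\otimes_{S'}M'$.

It remains to compare $M_1$ with $M$. Change of rings gives
\[
\Tor^S(\R,M_1)=\Tor^{S'}(\R,M')=\Tor^{\bar S}(\R,\bar S\otimes^{\mathbb L}_{S'}M').
\]
The last module is quasi-isomorphic to $M'/\sigma$, so these groups lie in excess $\geq-\epsilon$ by \eqref{barest}. Let $N$ be the cone of $M_1\to M$. By (iii) and the long exact sequence, $U=\Tor^S(\R,N)$ lies in excess $\geq1-\epsilon$. The minimal semifree resolution of $N$ has the form $S\otimes U$. Since $S/\sigma\geq-1$, filtering by the weight in $U$ gives $N/\sigma\geq-\epsilon$. Therefore $M/\sigma\geq-\epsilon$.
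\end{proof}

\subsection{Chain algebras}
Let $\cM_\rb(G)$ be the bar complex of finite signed Borel measures on the spaces $G^q$. Let $\cM_\rc(G)$ be the subcomplex of compactly supported measures. Thus $\cM_*(G)$ pairs with $C_*(G)$. The Eilenberg--Zilber shuffle map and integration give products
\[
\cM_*(G)\otimes\cM_*(H)\to\cM_*(G\times H),\qquad \cM_*(G)\otimes C_*(H)^\vee\to C_*(G\times H)^\vee.
\]
They are associative, and the first is graded symmetric.

\begin{lem}\label{kunneth}
Let $G=\GL_n(\D)$, and let $H$ be a Lie group with finitely many components. Then the second product is a quasi-isomorphism.
\end{lem}

\begin{proof}
Let $*=\rc$. The Fr\'echet complex $C_\rc(G)$ has finite-dimensional cohomology, so its differentials have closed range. The homology of its topological dual $\cM_\rc(G)$ is therefore dual to $\Hc^\bu(G)$. The claim is now the K\"unneth formula for continuous cohomology, which follows from van Est's theorem.

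Let $*=\rb$. The transposes of \eqref{smooth} show that $L^1(G^\bu)\subset\cM_\rb(G)$ is a homotopy equivalence. By Theorem~\ref{E} and the closed range theorem, the homology of $L^1(G^\bu)$ is finite-dimensional in each degree and dual to $\Hb^\bu(G)$. Choose a graded space $B\subset L^1(G^\bu)$ of cycles that maps isomorphically onto this homology. Evaluation $L^\infty(G^\bu)\to B^\vee$ is a quasi-isomorphism. Its cone is an exact, bounded below complex of injective Banach spaces, so it has a bounded contraction.

Now $L^\infty(G^p\times H^q)$ is the space of bounded operators from $L^1(H^q)$ to $L^\infty(G^p)$. Hence $L^\infty(G^\bu\times H^q)\to B^\vee\otimes L^\infty(H^q)$ is a quasi-isomorphism for every $q$. Pass to total complexes, and use \eqref{smooth} in both factors to return to continuous cochains. The Eilenberg--Zilber theorem applies to bounded continuous cochains, since its maps and homotopies are finite sums of simplicial operators. We obtain a quasi-isomorphism $C_\rb(G\times H)\to B^\vee\otimes C_\rb(H)$. Its algebraic dual is the restriction of the product to $B\otimes C_\rb(H)^\vee$. Since $B\to\cM_\rb(G)$ is a quasi-isomorphism, the lemma follows.
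\end{proof}

Let $(G_r)$ be a sequence of isometry groups over $\D$ from \eqref{families}. Put
\[
\tilde R_*=\R\oplus\bigoplus_{n\geq1}\cM_*(\GL_n(\D)),\qquad\tilde M_*=\bigoplus_{r\geq0}C_*(G_r)^\vee,
\]
with weights $n$ and $r$. Block sum makes $\tilde R_*$ an associative differential graded algebra. The Levi embeddings $\GL_n(\D)\times G_r\to G_{n+r}$ make $\tilde M_*$ a module over it.

Let $R_*$ and $M_*$ be obtained by taking, in each weight $n$, the coinvariants for conjugation by $\mathfrak S_n$. By (F2) and Lemma~\ref{kunneth} with $H$ trivial, this action is trivial on homology. So the quotient maps are quasi-isomorphisms. The products descend, and $R_*$ is graded-commutative, because exchanging two blocks is conjugation by a permutation matrix.

\subsection{Proof of Theorem~\ref{A}: the stability range}
We apply Proposition~\ref{alg} to $R_\rc\to R_\rb$ and $M_\rc\to M_\rb$, where $\sigma$ is the $0$-simplex of $\GL_1(\D)$. For the general linear families we take both modules to be zero. Multiplication by $\sigma$ is the stabilization map. So the homology of $M_*/\sigma$ in weight $r\geq1$ is dual to the relative group $\HH^\bu_*(G_r,G_{r-1})$ in the long exact sequence of the restriction. The same holds for $R_*/\sigma$ and the general linear groups. Hypothesis (i) is therefore Lemma~\ref{cont}.

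In weight $r$, the bar construction of $\tilde R_*$ with coefficients in $\tilde M_*$ has the terms
\[
\cM_*(\GL_{n_1}(\D))\otimes\dots\otimes\cM_*(\GL_{n_k}(\D))\otimes C_*(G_m)^\vee,\qquad n_1+\dots+n_k+m=r,
\]
shifted by $k$. By repeated use of Lemma~\ref{kunneth}, such a term maps quasi-isomorphically to $C_*(L_I)^\vee$, where $I=\{n_1,n_1+n_2,\dots,n_1+\dots+n_k\}$. Multiplying two adjacent factors corresponds to deleting an element of $I$. Hence
\[
\Tor^{R_*}_q(\R,M_*)\text{ in weight }r\ \cong\ \HH^q(T_*(G_r))^\vee.
\]
In the same way, for $n\geq1$,
\[
\Tor^{R_*}_{q+1}(\R,\R)\text{ in weight }n\ \cong\ \HH^q(T_*(\GL_n(\D)))^\vee.
\]
These identifications are compatible with the comparison maps. By Theorem~\ref{Dlevi}, the comparison maps are injective for $q\leq2r$ and for $q\leq2n-2$, respectively. Dualizing gives hypotheses (iii) and (ii).

We conclude that $R_\rb/\sigma\geq-1$ and $M_\rb/\sigma\geq-\epsilon$. For every sequence in \eqref{families}, this says that
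\[
\Hb^q(G_{r+1},G_r)=0\qquad\text{for }q\leq2r+1-\epsilon.
\]
The long exact sequence gives the first part of Theorem~\ref{A}.\qed

\subsection{Proof of Theorem~\ref{A}: sharpness}\label{sharp}
Let $H=\OO(p,m)$ with $p\geq m\geq2$ and $m$ even. Let $\chi\colon H\to\{\pm1\}$ be the character whose restriction to $\OO(p)\times\OO(m)$ is the determinant of the second factor. Let $e\in\Hc^m(H^\circ)$ be the Euler class of the bundle of negative definite $m$-planes. Conjugation by $H$ acts on $e$ through $\chi$.

Primary characteristic classes of flat bundles are bounded \cite{Gro,Buc}. By transfer from a cocompact lattice, $e$ lifts to a class $e_\rb\in\Hb^m(H^\circ)$; see also \cite{HO}. After averaging over $H/H^\circ$, we may assume that $H$ acts on $e_\rb$ through $\chi$. Then $e_\rb$ restricts to zero on every subgroup of $H^\circ$ that fixes a negative vector. Indeed, the reflection in that vector centralizes the subgroup and has $\chi=-1$.

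For $r\geq1$, restrict $e_\rb$ along
\[
\Sp_{2r}(\R)<\UU(d+r,r)<\OO(2d+2r,2r)^\circ.
\]
For either family we obtain a class in $\Hb^{2r}(G_r)$. Its image in continuous cohomology is the Chern class $\pm c_r$, which is non-zero in the rings of Lemma~\ref{cont}. The class vanishes on $G_{r-1}$, which fixes a negative vector.

Finally, let $G_r=\OO(d+r,r)$ with $r\geq2$ even. The square $e_\rb^2$ is invariant under $G_r$, so it defines a class in $\Hb^{2r}(G_r)$. Its image is the non-zero Pontryagin class $p_{r/2}$. It vanishes on $G_{r-1}^\circ$, and hence on $G_{r-1}$, since restriction to a subgroup of finite index is injective. Replacing $r$ by $r+1$ gives the second part of Theorem~\ref{A}.\qed

\subsection{Proof of Corollaries~\ref{B} and~\ref{Clat}}
We follow the reductions in \cite{DMH}. Each group $G'$ in Corollary~\ref{B} lies in a group $G$ from \eqref{families} that is generated by $G'$ and the center $Z(G)$. Both groups surject onto $G/Z(G)$ with abelian kernel. By (F2), the restriction $\Hb^\bu(G)\to\Hb^\bu(G')$ is bijective, and Corollary~\ref{B} follows.

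The groups $G_r$ in Corollary~\ref{Clat} are, for $r\geq1$, the points of simply connected almost simple groups of rank $r$. For a lattice $\Gamma_r<G_r$, the restriction $\Hb^q(G_r)\to\Hb^q(\Gamma_r)$ is always injective \cite[8.6.2]{Mon01}, and it is bijective for $q<2r$ \cite[Corollary~1.4]{Mon10}. So for $q\leq2r+1$, the map in Corollary~\ref{Clat} is identified with the composition
\[
\Hb^q(G_{r+1})\to\Hb^q(G_r)\to\Hb^q(\Gamma_r).
\]
By Theorem~\ref{A} and Corollary~\ref{B}, both arrows are injective in these degrees, and both are bijective for $q\leq2r-1$.\qed

\end{document}
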